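# Self-similarity and power-law tails for Maxwell molecules under arbitrary deformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Homoenergetic solutions of the Boltzmann equation for Maxwell molecules are known to become self-similar when the deformation matrix is small. For an arbitrary matrix, with or without angular cutoff, we give a necessary and sufficient condition for a finite-energy self-similar profile to exist. When it exists, the profile is unique up to scaling and attracts all finite-energy solutions. Unless it is Maxwellian, it has an exact power-law tail, as conjectured for shear flow in the 1990s. For strong shear the condition fails, and the energy is carried by a vanishing fraction of the molecules.

## 1. Introduction

Let $A$ be a real $3\times3$ matrix. Homoenergetic flows of a Maxwell gas lead to the equation
$$\partial_tf=\operatorname{div}_v(Av\,f)+Q(f,f),\qquad v\in\mathbb R^3, \tag{1}$$
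for probability measures $f_t$, where
$$\int\psi\,dQ(f,f)=\iint\!\!\int_{\mathbb S^2} b(\cos\theta)\,[\psi(v')-\psi(v)]\,d\sigma\,f(dv)f(dv_*).$$
Here $v'=\frac12(v+v_*+|v-v_*|\sigma)$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. The azimuth is always integrated first. *Uniform shear flow* with rate $K>0$ is the case $Av=Kv_2e_1$.

The kernel $b\ge0$ is bounded away from $\theta=0$, meaning bounded on each interval $[\theta_0,\pi]$ with $\theta_0>0$. We assume one of the following.

* **Cutoff:** $\int b\,d\sigma<\infty$ and $\liminf_{\theta\to0}b>0$. We then set $s=0$.
* **Non-cutoff:** $\theta^{2+2s}b(\cos\theta)$ has a finite positive limit at $\theta=0$, for some $s\in(0,1)$. True Maxwell molecules have $s=1/4$.

Subtracting the mean from a solution gives a solution, so all solutions are taken centred. We write $V_t$ for a random vector with law $f_t$. A *profile* is the law $F$ of a centred vector $V$ with $0<\mathbb E|V|^2<\infty$ such that, for some $c\in\mathbb R$, the law of $e^{ct}V$ solves (1).

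### Previous results

For small $\|A\|$ and cutoff kernels, James, Nota and Velázquez [12] constructed a profile. Bobylev, Nota and Velázquez [7] proved that it is unique and attracts data having a moment of order greater than two. They also showed that its $m$-th moment is finite if $\|A\|\le\varepsilon_m$. Bobylev [5] made the smallness condition explicit. Duan and Liu [9] proved smoothness and stability for small shear, and Kepka [13] treated non-cutoff kernels with $\|A\|$ small.

Two questions remained open. Both are recorded in [13, §1].

1. Does self-similar behaviour persist when $A$ is not small?
2. Does the profile have a power-law tail?

Moment computations and simulations by Montanero, Santos and Garzó [16, 17] pointed to such a tail. The expected picture, summarized in [1], was a finite-energy profile with an algebraic tail at every nonzero shear rate. Acedo, Santos and Bobylev [1] derived the tail formally for a two-dimensional Fokker–Planck model, above a threshold shear rate. To our knowledge it has not been proved for (1) for any $A$.

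### New results

Put $M=-A^T$ and $k^\pm=\frac12(k\pm|k|\sigma)$. With $\theta$ now the angle between $k$ and $\sigma$, define
$$\mathcal Lu=Mk\cdot\nabla u+\mathcal L_0u,\qquad \mathcal L_0u(k)=\int b\,[u(k^+)+u(k^-)-u(k)]\,d\sigma .$$
For $p>2s$, let $\Lambda(p)$ be the principal eigenvalue of $\mathcal L$ on functions homogeneous of degree $p$, and let $h_p>0$ be its eigenfunction. Proposition 6 constructs them and shows that $\Lambda$ is convex and analytic. Set
$$\beta=\frac{\Lambda(2)}2,\qquad \gamma=\Lambda'(2)-\beta,\qquad c_*=\inf_{2s<p\le2}\frac{\Lambda(p)}p .$$
By convexity, $c_*<\beta$ if and only if $\gamma>0$. Likewise $\gamma<0$ if and only if $\Lambda(p)<p\beta$ for some $p>2$.

**Theorem 1 (dichotomy).** Let $A$ be arbitrary and $0<\mathbb E|V_0|^2<\infty$. Then $e^{-2\beta t}\mathbb E|V_t|^2$ has a limit $E_\infty\in(0,\infty)$, and $\mathbb P(|V_t|>e^{ct})\to0$ exponentially for every $c>c_*$.

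1. If $\gamma<0$, there is exactly one profile $F$ with $\mathbb E|V|^2=1$. It is even, and $e^{-\beta t}V_t\to\sqrt{E_\infty}\,V$ in the Wasserstein distance $W_2$.
2. If $\gamma\ge0$, there is no profile, and $e^{-\beta t}V_t\to0$ in probability.

If $A+A^T$ is a multiple of the identity, the profile is Maxwellian. Every other profile has a power-law tail.

**Theorem 2 (tails).** Suppose $\gamma<0$ and $A+A^T$ is not a multiple of the identity. Then $\Lambda(p)=p\beta$ has a unique root $p^*\in(2,\infty)$. There are $C_1,C_2\in(0,\infty)$ such that, as $R\to\infty$,
$$F(|v|>R)\sim C_1R^{-p^*},\qquad F(|k\cdot v|>R)\sim C_2\,h_{p^*}(k)\,R^{-p^*}\quad(k\ne0).$$

Let $\bar b=\frac34\int b\sin^2\theta\,d\sigma$.

**Theorem 3 (both cases occur).**

1. If $\|A\|<\bar b/12$, then $\gamma<0$.
2. If $A_0$ is a normal matrix and $A=aA_0$, then $\gamma<0$ for all large $a$.
3. For uniform shear flow, $\beta\sim(\bar b/12)^{1/3}K^{2/3}$ as $K\to\infty$. In contrast, $c_*=O(K^{2s/(1+2s)+\varepsilon})$ for every $\varepsilon>0$, and $c_*=O(\log K)$ in the cutoff case. Hence $\gamma>0$ for all large $K$.
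4. For uniform shear flow with $b=1/4\pi$, we have $\gamma<0$ if $K\le1.2$ and $\gamma>0$ if $K\ge1000$.

Thus the conjectured tail is present whenever a shear profile exists, however small $K$ is. The expectation that a profile exists for every $K$ is false.

When $\gamma\ge0$ we do not decide whether another rescaling has an infinite-energy limit. We also do not claim that $\gamma$ changes sign only once as $K$ increases.

### Method

We start from the argument of Bassetti and Toscani [3, §4] for a population model with growing mean. They rescale by the mean and use a transform metric of order $r$, which contracts at rate $\alpha_r-r\alpha_1$. The sign of the same quantity decides which moments of the limit are finite. The metric comes from [10], and related scalar results are in [2, 6].

In (1) the growth rate depends on the direction of $k$, and estimating it by the worst direction forces $A$ to be small. We replace the weight $|k|^p$ in the metric by $h_p(k)$, which makes the argument sharp.

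The condition $\gamma<0$ is the analogue of Biggins' condition for branching random walks [4]. Our proof of its necessity adapts the change of measure in [15]. The analytic continuation of moments in §5 follows an idea used for smoothing transforms in [8]. The duality in §3 is modelled on the theory of random matrix products [11].

## 2. Preliminaries

We use the standard well-posedness theory ([12, §4], [7, §4], [13, §2]). Each finite-energy datum has a unique weak solution with locally bounded energy. Any moment of order $p\ge2$ that is finite initially stays locally bounded. By truncation, the weak formulation then holds for all $\psi\in C^2$ with $|D^2\psi|\le C(1+|v|)^{p-2}$.

Take $\psi(v)=g(k\cdot v)$, and put $G(t,k)=\mathbb Eg(k\cdot V_t)$. Apply to $\sigma$ the reflection exchanging the directions of $k$ and $v-v_*$. This gives Bobylev's identity
$$\partial_tG=Mk\cdot\nabla G+\int b\,\big[\mathbb Eg(k^+\cdot V_t+k^-\cdot V_t')-G(t,k)\big]\,d\sigma, \tag{2}$$
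where $V_t'$ is an independent copy of $V_t$.

In particular, $q_t(k)=\mathbb E(k\cdot V_t)^2$ solves $\partial_tq_t=\mathcal Lq_t$. For a quadratic form $q(k)=k\cdot Bk$, averaging over the azimuth gives
$$\mathcal L_0q=-\bar b\,\big(q-\tfrac13(\operatorname{tr}B)|k|^2\big). \tag{3}$$

### The semigroup of $\mathcal L$

Define a measure $\nu$ on $\{\eta\in\mathbb S^2:\eta_1>0\}$ by
$$\int\psi\,d\nu=\int b(\sigma_1)\sum_\pm|e_1^\pm|^2\,\psi\big(e_1^\pm/|e_1^\pm|\big)\,d\sigma .$$
It is invariant under rotations about $e_1$ and integrates $|\eta-e_1|^2$. Its density is bounded below near $e_1$. If $\eta$ is the direction of $e_1^\pm$, then $e_1^\pm=\eta_1\eta$.

Take a Poisson process of points $(t,\eta)$ with intensity $dt\,\nu(d\eta)$. Let $R_\eta$ be the rotation in the plane of $e_1$ and $\eta$ that takes $e_1$ to $\eta$. Define $O_t\in SO(3)$ and $n_t=O_te_1$ by the drift
$$\dot O=\big((Mn)n^T-n(Mn)^T\big)O$$
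and the jumps $O\mapsto OR_\eta$.

For infinite $\nu$, this is a stochastic differential equation with smooth coefficients on a compact group, driven by the Lévy process $\sum(R_\eta-I)$. The truncations of this sum to $|\eta-e_1|>\varepsilon$ converge, because the azimuthal mean of $R_\eta-I$ is $O(|\eta-e_1|^2)$.

Starting from $n_0=k/|k|$, set
$$S_t=-\sum_{(r,\eta):\,r\le t}\log\eta_1,\qquad X_t=|k|\exp\Big(\int_0^tMn_r\cdot n_r\,dr-S_t\Big)n_t .$$
By the rotation invariance of $\nu$, the law of $(X,S)$ does not depend on the choice of $O_0$. So this pair is a strong Markov process, and
$$P_tu(k)=\mathbb E_k\big[e^{2S_t}u(X_t)\big]$$
is a positive semigroup that preserves homogeneity. We record three properties.

**(P1)** For $p>2s$,
$$\mathbb Ee^{(2-p)S_t}=\exp\Big(t\int b\,\big(\cos^p\tfrac\theta2+\sin^p\tfrac\theta2-1\big)d\sigma\Big)<\infty.$$
Hence $P_t|\cdot|^p$ is bounded above and below by positive multiples of $|k|^p$, locally uniformly in $t$.

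**(P2)** Fix $\kappa>0$. With probability tending to one as $t\to0$, uniformly in the starting point, $n$ moves by less than $\kappa$ during $[0,t]$ and $S_t\le\kappa t$. This holds because the coefficients are bounded and $S$ is a subordinator without drift. It also holds for any smaller jump measure invariant under rotations about $e_1$.

**(P3)** Call $u(t,k)$ *admissible* if it is $C^{1,2}$ for $k\neq0$ and, for some $p>2s$,
$$|u|+|\partial_tu|+|k||\nabla u|+|k|^2|D^2u|\le C|k|^p$$
on bounded sets. For such $u$,
$$u(t)=P_tu(0)+\int_0^tP_{t-r}\big[(\partial_t-\mathcal L)u(r)\big]\,dr. \tag{4}$$

To prove (4), apply Itô's formula to $e^{2S_r}u(t-r,X_r)$. The drift of $X$ is $MX$. Since $|k^+|^2+|k^-|^2=|k|^2$, the jumps contribute
$$\int b\sum_\pm\frac{|k^\pm|^2}{|k|^2}\Big[\frac{|k|^2}{|k^\pm|^2}u(k^\pm)-u(k)\Big]d\sigma=\mathcal L_0u .$$
The resulting local martingale is dominated by $Ce^{(2-p)_+S_t}$, so it is a martingale by (P1).

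In particular, (4) gives $q_t=P_tq_0$.

### Two lemmas

The first lemma is a form of the comparison principle of [7, 13].

**Lemma 4.** The characteristic functions $\varphi_t,\psi_t$ of two centred finite-energy solutions satisfy $|\varphi_t-\psi_t|\le P_t|\varphi_0-\psi_0|$.

*Proof.* Let $D=\varphi-\psi$ and $W=(D,\varepsilon|k|^2)\in\mathbb C\times\mathbb R$. The function $u=|W|$ is admissible with $p=2$. By (2),
$$(\partial_t-Mk\cdot\nabla)W=\int b\,[W_++W_--W]\,d\sigma-(0,2\varepsilon Mk\cdot k),$$
where
$$W_+=\big(D(k^+)\varphi(k^-),\varepsilon|k^+|^2\big),\qquad W_-=\big(\psi(k^+)D(k^-),\varepsilon|k^-|^2\big).$$
We have $|W_\pm|\le u(k^\pm)$. Taking the real inner product with $W/u$ gives $(\partial_t-\mathcal L)u\le2\varepsilon\|M\||k|^2$. Apply (4) and let $\varepsilon\to0$. ∎

The second lemma says that small-angle collisions can turn $X$ in any direction with a prescribed loss of length.

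**Lemma 5.** Let $\ell\ge0$ and $0<\varepsilon<1$. There are a stopping time $\tau$ and a nonzero measure $\lambda$ on $(0,\varepsilon)$ such that, for all $k\in\mathbb S^2$ and $j\in\{0,1\}$,
$$\mathbb P_k\big(\tau\in dt,\ n_\tau\in dm,\ |S_\tau-j\ell|\le\varepsilon\big)\ge\lambda(dt)\,dm\quad\text{on }(0,\varepsilon)\times\mathbb S^2 .$$

*Proof.* The measure $\nu$ dominates a positive multiple $\nu_0$ of surface measure on a cap of radius $2\alpha<\pi/2$ about $e_1$. Split the jumps into independent *marked* and *unmarked* families, with intensities $\nu_0$ and $\nu-\nu_0$. A marked jump sends $n$ to a uniform point of the cap of radius $2\alpha$ about $n$.

A jump through an angle $x$ adds the cost $-\log\cos x=O(x^2)$ to $S$. So an arc of length at most $\pi$, cut into many equal steps, has arbitrarily small cost. The cost $\ell$ can also be spent exactly in finitely many steps of length at most $\alpha$. Hence there is an $N$ such that, for all $k,m,j$, some chain $k=y_0,\dots,y_N=m$ has steps of length at most $\alpha$ and total cost within $\varepsilon/2$ of $j\ell$.

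Let $\tau$ be the $N$-th marked time, and fix a small $\kappa>0$. By (P2), choose $\delta<\varepsilon$ so that the unmarked process changes $n$ and $S$ by less than $\kappa$ during $[0,\delta]$, with probability at least $1/2$.

Condition on the first $N$ marked times, with $\tau<\delta$. With probability at least $(c\kappa^2)^N$, both of the following occur:

* $n$ and $S$ change by less than $\kappa$ in each of the $N$ intervals preceding a marked jump;
* for each $i<N$, the $i$-th marked jump lands within $\kappa$ of $y_i$.

Take $\kappa$ small in terms of $N,\alpha,\varepsilon$. Then on this event $m$ lies in the cap about $n_{\tau-}$, and a last jump to $m$ gives $|S_\tau-j\ell|\le\varepsilon$. The required conditional density at $m$ is therefore bounded below, uniformly in $k,m,j$. Take for $\lambda$ a small multiple of the law of $\tau$ restricted to $(0,\delta)$. ∎

## 3. The principal eigenvalue

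Let $\mathcal B$ be the space of bounded Borel functions on $\mathbb S^2$, with the supremum norm. On functions homogeneous of complex degree $z$, the operator $P_1$ acts as
$$T_zg(k)=\mathbb E_k\big[e^{2S_1}|X_1|^zg(n_1)\big],\qquad g\in\mathcal B.$$
By (P1), $T_z$ is holomorphic in operator norm for $\operatorname{Re}z>2s$.

**Proposition 6.** Let $p>2s$.

**(a)** There are $\Lambda(p)\in\mathbb R$, a continuous $p$-homogeneous function $h_p$ that is positive for $k\ne0$, and a finite positive measure $\pi_p$ on $\mathbb S^2$ such that $P_th_p=e^{\Lambda(p)t}h_p$ and
$$\|e^{-\Lambda(p)t}P_tu-\pi_p(u)h_p\|_{\mathcal B}\le Ce^{-ct}\|u\|_{\mathcal B}$$
for all $p$-homogeneous $u$, with $c>0$. If $u\ge0$ is continuous and not identically zero, then $\pi_p(u)>0$. The function $h_2$ is a quadratic form.

**(b)** $\Lambda$ is convex and extends holomorphically near $p$. For $z$ near $p$, $e^{\Lambda(z)}$ is a simple eigenvalue of $T_z$ with holomorphic eigenprojection. The rest of the spectrum lies in a disc of radius smaller than $e^{\Lambda(p)}$.

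**(c)** If $z=p+iy$ with $y\ne0$, the spectral radius of $T_z$ is smaller than $e^{\Lambda(p)}$.

*Proof.* **Positivity.** Let $u\ge0$ be continuous, $p$-homogeneous and nonzero. It is bounded below on some cap. Use Lemma 5 with $\ell=0$ to reach the concentric cap of half the radius, and (P2) to remain in the larger cap until time $\varepsilon$. For small $\varepsilon$ this gives $\inf_{\mathbb S^2}P_\varepsilon u>0$. By (P1),
$$\inf_{\mathbb S^2}P_1u>0. \tag{5}$$

**An invariant cone.** Let $\tilde{\mathcal L}$ and $\tilde P_t$ correspond to $M^T$, acting on a variable $v$. Let $\Psi(k,v)=g(k\cdot v)$, where $g(x)=x^2(x^2+\varepsilon)^{p/2-1}$.

We have $\mathcal L\Psi=\tilde{\mathcal L}\Psi$. The drift terms agree directly, and the collision terms agree by the reflection exchanging the directions of $k$ and $v$. By (4) and Fubini's theorem, $P_t\tilde P_r\Psi$ has equal and continuous derivatives in $t$ and $r$. Hence $P_1\Psi=\tilde P_1\Psi$. Letting $\varepsilon\to0$ gives
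$$P_1\big(|v\cdot(\,\cdot\,)|^p\big)(k)=\tilde{\mathbb E}_v\big[e^{2\tilde S_1}|k\cdot\tilde X_1|^p\big].$$
So $P_1$ preserves the cone of functions $k\mapsto\int_{\mathbb S^2}|k\cdot w|^p\mu(dw)$, where $\mu$ is a finite positive measure.

The elements of this cone with integral one over $\mathbb S^2$ form a compact convex subset of $C(\mathbb S^2)$. Schauder's theorem, applied to $h\mapsto P_1h/\int_{\mathbb S^2}P_1h$, gives $h_p$ in the cone with $P_1h_p=e^{\Lambda(p)}h_p$. It is positive by (5). For $p=2$ it is a quadratic form.

**Spectral gap.** Lemma 5 with $\ell=0$ and the strong Markov property give, for $p$-homogeneous $u\ge0$ and $|k|=1$,
$$P_1u(k)\ge c\iint P_{1-t}u(m)\,\lambda(dt)\,dm .$$
The right side is a nonzero measure applied to $u$, and it does not depend on $k$. Thus the Markov operator $w\mapsto T_p(h_pw)/(e^{\Lambda(p)}h_p)$ satisfies Doeblin's condition. This proves the estimate in (a) at integer times.

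Since $P_t$ commutes with $P_1$, it follows that $P_th_p=c(t)h_p$. The function $c(t)$ is positive, multiplicative and locally bounded, so it equals $e^{\Lambda(p)t}$. The estimate then extends to all $t$. Finally, $\pi_p(u)=e^{-\Lambda(p)}\pi_p(P_1u)>0$ by (5). This proves (a).

By (a), $\Lambda(p)=\lim_{t\to\infty} t^{-1}\log\mathbb E_k[e^{2S_t}|X_t|^p]$, which is convex by Hölder's inequality. The rest of (b) is analytic perturbation of a simple isolated eigenvalue.

**Proof of (c).** Apply Lemma 5 with $\ell=\pi/|y|$. Choose $\varepsilon$ so small that
$$\big||X_\tau|^{iy}-(-1)^j\big|\le\tfrac12\quad\text{whenever }\tau<\varepsilon\text{ and }|S_\tau-j\ell|\le\varepsilon .$$
Let $u$ be $z$-homogeneous with $|u|\le h_p$, and fix $k\in\mathbb S^2$. After multiplying $u$ by a unimodular constant, we may assume $P_1u(k)\ge0$. For $m\in\mathbb S^2$, write $P_{1-t}u(m)=\zeta(t,m)P_{1-t}h_p(m)$ with $|\zeta|\le1$.

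Since $h_p-\operatorname{Re}u\ge0$, the strong Markov property gives
$$P_1h_p(k)-P_1u(k)\ge\mathbb E_k\Big[e^{2S_\tau}P_{1-\tau}h_p(X_\tau)\Big(1-\operatorname{Re}\big(\zeta(\tau,n_\tau)|X_\tau|^{iy}\big)\Big);\ \tau<\varepsilon\Big].$$
For each $(t,m)$, choose $j$ with $\operatorname{Re}((-1)^j\zeta(t,m))\le0$. On the corresponding event of Lemma 5, the last factor is at least $1/2$ and the other factors are bounded below.

So the right side exceeds a positive constant independent of $k$ and $u$. Hence $T_z$ has norm smaller than $e^{\Lambda(p)}$ for the equivalent norm $\sup|u|/h_p$. ∎

Applying (4) to $e^{ct}\psi$ gives a useful test. If $\psi\ge0$ is nonzero, $p$-homogeneous and $C^2$ away from $0$, then
$$\mathcal L\psi\le c\psi\ \Rightarrow\ \Lambda(p)\le c,\qquad \mathcal L\psi\ge c\psi\ \Rightarrow\ \Lambda(p)\ge c. \tag{6}$$

Now define
$$d_p(f,g)=\sup_{k\ne0}\frac{|\hat f(k)-\hat g(k)|}{h_p(k)}.$$
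Lemma 4 and Proposition 6 give the basic estimate for two solutions:
$$d_p(f_t,g_t)\le e^{\Lambda(p)t}\,d_p(f_0,g_0). \tag{7}$$

## 4. Proof of Theorem 1

Let $\varphi_t=\hat f_t$. For $2s<p\le2$ we have $d_p(f_0,\delta_0)<\infty$. By (7) and the truncation inequality for characteristic functions,
$$\mathbb P(|V_t|>R)\le C\sup_{|k|\le1/R}|1-\varphi_t(k)|\le Ce^{\Lambda(p)t}R^{-p}.$$
This proves the assertion about $c_*$.

Replacing $V_t$ by $e^{-ct}V_t$ replaces $A$ by $A+cI$ and $\Lambda(p)$ by $\Lambda(p)-cp$. It leaves $\gamma$ unchanged. **In this section and the next we therefore assume $\beta=0$.** Then $\Lambda(2)=0$ and $\gamma=\Lambda'(2)$.

Write $q(k)=h_2(k)=k\cdot Bk$, normalized by $\operatorname{tr}B=1$. By Proposition 6,
$$q_t=P_tq_0\to E_\infty q,\qquad E_\infty=\pi_2(q_0)>0.$$
This proves the assertion about the energy. It also shows that every profile is a stationary solution.

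### The case $\gamma<0$

Choose $p\in(2,3]$ with $\Lambda(p)<0$. Let $g_t$ be the solution whose initial characteristic function is $e^{-q/2}$. It is even and has constant covariance $B$. By Taylor's formula, $d_p(g_t,g_0)<\infty$, and (7) gives
$$d_p(g_{j+t},g_j)\le e^{\Lambda(p)j}d_p(g_t,g_0).$$

The tight sequence $(g_j)_{j\in\mathbb N}$ therefore converges in $d_p$ to an even law $F$ of finite energy. Since $d_p(F,g_0)<\infty$, its covariance is $B$. For each $t$, the laws $g_{j+t}$ converge to $F$. By (7), they also converge to the solution at time $t$ started from $F$. Hence $F$ is stationary, and so are its dilates.

Return to the general solution, and put $\Phi(k)=\hat F(\sqrt{E_\infty}\,k)$. Given $\varepsilon>0$, choose $t_0$ with $|q_{t_0}-E_\infty q|\le\varepsilon q$. Second-order expansion at $0$, together with boundedness elsewhere, gives
$$|\varphi_{t_0}-\Phi|\le\varepsilon q+C_\varepsilon h_p.$$
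By Lemma 4,
$$|\varphi_{t_0+t}-\Phi|\le\varepsilon q+C_\varepsilon e^{\Lambda(p)t}h_p.$$
Thus $\varphi_t\to\Phi$ pointwise. The second moments also converge, so the convergence holds in $W_2$. Applying this to a stationary solution proves uniqueness.

### The case $\gamma\ge0$

Let $(\xi_j)$ be the Markov chain on $\mathbb R^3\setminus\{0\}$ with transition operator $\mathsf Rw=P_1(qw)/q$. We claim that, from every starting point,
$$\sup_j|\xi_j|=\infty\quad\text{almost surely}. \tag{8}$$

Choose eigenvectors $g_z\in\mathcal B$ of $T_z$, holomorphic near $z=2$, with $g_2=q$. Differentiate the eigenvalue equation at $z=2$ and take real parts. This gives $\mathsf R\chi=\chi+\gamma$, where
$$\chi(k)=\log|k|+\operatorname{Re}\frac{\partial_zg_z|_{z=2}}{q}\Big(\frac k{|k|}\Big)=\log|k|+O(1).$$

So $Y_j=\chi(\xi_j)-j\gamma$ is a martingale. Its increments are bounded above, because $|X_1|\le|k|e^{\|M\|-S_1}$. Stopping it when it first exceeds a given level shows that it converges almost surely on $\{\sup_j Y_j<\infty\}$.

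On the other hand, $S_1$ is unbounded and the weight $e^{2S_1}q(X_1)/q(k)$ is bounded below. Hence the event $Y_{j+1}-Y_j\le-1$ has conditional probability bounded below. It occurs infinitely often, by the conditional Borel–Cantelli lemma. Thus $Y_j$ does not converge, and $\sup_j Y_j=\infty$. Since $\gamma\ge0$, (8) follows.

Now let
$$w(k)=\limsup_{t\to\infty}\frac{|1-\varphi_t(k)|}{q(k)}.$$
Lemma 4, with $\delta_0$ as the second solution, gives $|1-\varphi_t|\le Cq$ and $|1-\varphi_{t+1}|\le P_1|1-\varphi_t|$. By Fatou's lemma,
$$0\le w\le\min(C,2/q),\qquad w\le\mathsf Rw.$$
So $w(\xi_j)$ is a bounded submartingale, and it converges. By (8), its limit is zero. Hence $w=0$.

Therefore $V_t\to0$ in probability. In particular, no stationary solution has finite nonzero energy. ∎

## 5. Proof of Theorem 2

We keep the normalization $\beta=0$.

**Step 1: the root $p^*$ exists.** Average the equation $\mathcal Lq=0$ over the sphere. By (3), this gives $\operatorname{tr}(BM)=0$. Since $B$ is positive definite and $M+M^T\neq0$, the matrix $M+M^T$ has a positive eigenvalue. Hence $Mn\cdot n\ge3a_0>0$ on some cap, of radius $2\kappa$ say.

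By (P2), fix $t_0>0$ such that, with probability at least $1/2$, $n$ moves by less than $\kappa$ during $[0,t_0]$ and $S_{t_0}\le a_0t_0$. Use Lemma 5, with $\ell=0$ and small $\varepsilon$, to reach first the concentric cap of radius $\kappa$. From every unit starting vector we then have, with probability at least some $c_0>0$,
$$\log|X_{t_0}|\ge-\varepsilon(1+\|M\|)+3a_0(t_0-\varepsilon)-a_0t_0\ge a_0t_0 .$$

Thus $P_{t_0}|\cdot|^p\ge c_0e^{pa_0t_0}|\cdot|^p$, with $c_0$ independent of $p$. Iteration gives
$$\Lambda(p)\ge pa_0+t_0^{-1}\log c_0.$$
Now $\Lambda$ is convex, $\Lambda(2)=0$ and $\Lambda'(2)<0$. So it has a unique zero $p^*>2$. It is negative on $(2,p^*)$, and $\Lambda'(p^*)>0$.

**Step 2: moments of order below $p^*$ are finite.** For $p=\operatorname{Re}z>2$, let
$$D_z(x,y)=\tfrac12\big(|x+y|^z+|x-y|^z\big)-|x|^z-|y|^z .$$
Taylor's formula gives $|D_z|\le C\max(|x|,|y|)^{p-2}\min(|x|,|y|)^2$, locally uniformly in $z$. Therefore
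$$|D_z(x,y)|\le C\big(|x|^{p-2}y^2+\mathbf 1_{\{p>4\}}\,x^2|y|^{p-2}\big).$$

For an even solution, put
$$G_z(k)=\mathbb E|k\cdot V_t|^z,\qquad \rho_z(k)=\int b\;\mathbb ED_z(k^+\cdot V_t,\,k^-\cdot V_t')\,d\sigma .$$
Since $|k^-|=|k|\sin(\theta/2)$,
$$|\rho_z(k)|\le C|k|^p\big(1+\mathbb E|V_t|^{\max(2,p-2)}\big)^2. \tag{9}$$
If the $p$-th moment is finite, (2) and evenness give
$$\partial_tG_z=\mathcal LG_z+\rho_z. \tag{10}$$

Apply this to the solution $g_t$ of §4, all of whose moments are locally bounded. For $2<p<p^*$ we have $\Lambda(p)<0$. By (4), (9) and (10), the $p$-th moment is bounded uniformly in time whenever the moment of order $\max(2,p-2)$ is.

The energy of $g_t$ is constant, so induction gives a uniform bound for every $p<p^*$. By Fatou's lemma, $F$ has finite moments of all orders $p<p^*$.

**Step 3: analytic continuation.** From now on $G_z$ and $\rho_z$ refer to the stationary solution $F$, and we regard them as elements of $\mathcal B$. By (4) and (10),
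$$(I-T_z)G_z=J_z:=\int_0^1P_r\rho_z\,dr,\qquad 2<\operatorname{Re}z<p^* .$$
By (9) and Step 2, $\rho_z$ and $J_z$ are holomorphic in the larger strip $2<\operatorname{Re}z<p^*+2$.

By Proposition 6(a) and (c), $I-T_z$ is invertible for $2<\operatorname{Re}z\le p^*$, except at $z=p^*$. Near $p^*$, Proposition 6(b) gives
$$(I-T_z)^{-1}=\frac{\Pi_z}{1-e^{\Lambda(z)}}+\text{a holomorphic term},$$
where $\Pi_z$ is the eigenprojection and $\Pi_{p^*}g=\pi_{p^*}(g)h_{p^*}$. Consequently
$$G_z-\frac{C_0\,h_{p^*}}{p^*-z},\qquad\text{where } C_0=\frac{\pi_{p^*}(J_{p^*})}{\Lambda'(p^*)}, \tag{11}$$
extends holomorphically across the line $\operatorname{Re}z=p^*$.

We check that $C_0>0$. For real $p>2$ and $xy\ne0$,
$$\tfrac12\big(|x+y|^p+|x-y|^p\big)\ge(x^2+y^2)^{p/2}>|x|^p+|y|^p .$$
Also $D_p(x,y)=0$ when $xy=0$. The covariance of $F$ is positive definite, so $\rho_{p^*}>0$ everywhere on the sphere. Hence $J_{p^*}>0$ everywhere, and $C_0>0$.

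**Step 4: the Tauberian argument.** We use the Wiener–Ikehara theorem [14, Ch. III]. Let $U$ be nondecreasing, and suppose that $\int_0^\infty e^{-wx}dU(x)$ converges for $\operatorname{Re}w>1$. If this transform minus $c/(w-1)$ extends continuously to $\operatorname{Re}w\ge1$, then $e^{-x}U(x)\to c$.

Let $Z=|k\cdot V|$ and $U(x)=\mathbb E[Z^{p^*+1};\,1<Z\le e^x]$. The transform of $U$ is $\mathbb E[Z^z;Z>1]$, where $z=p^*+1-w$. The remaining part $\mathbb E[Z^z;Z\le1]$ is holomorphic for $\operatorname{Re}z>0$. By (11), $U(x)\sim ce^x$ with $c=C_0h_{p^*}(k)$. Integration by parts gives
$$\mathbb P(Z>e^x)=\int_{(x,\infty)}e^{-(p^*+1)y}\,dU(y)\sim\frac c{p^*}\,e^{-p^*x}.$$

Finally,
$$\mathbb E|V|^z=\frac{z+1}{4\pi}\int_{\mathbb S^2}G_z(k)\,dk,$$
so the same argument applies to $Z=|V|$. ∎

## 6. Proof of Theorem 3

We no longer normalize $\beta$.

### Small matrices

We have $\mathcal L_0|k|^2=0$ and $\mathcal L_0|k|^4=-\frac23\bar b|k|^4$. By (6), $\beta\ge-\|A\|$ and $\Lambda(4)\le4\|A\|-\frac23\bar b$. If $\|A\|<\bar b/12$, then $\Lambda(4)<4\beta$, so $\gamma<0$.

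### Large normal matrices

Write $M=a(\Sigma+\Omega)$, where $\Sigma$ is symmetric, $\Omega$ is antisymmetric, and the two commute. After adding a multiple of the identity, we may assume that $\Sigma\le0$ and that its kernel $E$ is nontrivial. Let $\Pi$ be the orthogonal projection onto $E$.

For a unit vector $k\in E$, put $x=|\Pi k^+|$, $y=|\Pi k^-|$ and
$$\mu(p)=\int b\,(x^p+y^p-1)\,d\sigma .$$
By symmetry, $\mu(p)$ does not depend on $k$. By (3), $\mathcal L|\Pi k|^2\ge\mu(2)|\Pi k|^2$ on all of $\mathbb R^3$. Hence $\Lambda(2)\ge\mu(2)$ for every $a$.

Fix $p\in(2,3)$ and let $\psi_\varepsilon=(|\Pi k|^2+\varepsilon|k|^2)^{p/2}$. On the sphere,
$$\frac{\mathcal L\psi_\varepsilon}{\psi_\varepsilon}=a\,\frac{p\varepsilon\,\Sigma k\cdot k}{|\Pi k|^2+\varepsilon}+\frac{\mathcal L_0\psi_\varepsilon}{\psi_\varepsilon}.$$
Both fractions are continuous. The first is negative off $E$ and zero on $E$. As $a\to\infty$, the maximum of the right side therefore tends to the maximum of the second fraction over $E\cap\mathbb S^2$.

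As $\varepsilon\to0$, that maximum tends to $\mu(p)$, because $\psi_\varepsilon\to|\Pi k|^p$ in $C^2$ on the unit ball. By (6),
$$\limsup_{a\to\infty}\Lambda(p)\le\mu(p).$$

It remains to show $\mu(p)<\frac p2\mu(2)$. The function $H(x)=x^p-\frac p2x^2$ decreases on $[0,1]$. For $0<\theta<\pi$ we have $x,y\in(0,1)$ and $x+y\ge1$. Thus
$$H(x)+H(y)-H(1)\le x^p+(1-x)^p-1+px(1-x).$$
The right side is strictly convex in $p$ and vanishes at $p=2$ and $p=3$. So it is negative. Integrating against $b$ gives $\mu(p)-\frac p2\mu(2)<0$, as required.

### Strong shear

Here $Mk=-Kk_1e_2$. Let $\beta_0>0$ solve
$$3\beta_0(2\beta_0+\bar b)^2=\bar bK^2. \tag{12}$$
Put $x=K/(2\beta_0+\bar b)$ and
$$q(k)=|k|^2-2xk_1k_2+2x^2k_1^2.$$
This form is positive definite, and (3) gives $\mathcal Lq=2\beta_0q$. By (6), $\beta=\beta_0$. This is the classical energy growth rate (see [1]), and (12) gives its stated asymptotics.

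To bound $c_*$, let $2s<p\le2$ and $L\ge1$. Set
$$\|k\|_L^2=L^2k_1^2+k_2^2+k_3^2,\qquad\psi=\|k\|_L^p.$$
Then
$$Mk\cdot\nabla\psi\le\frac{pK}{2L}\psi,\qquad \|k^-\|_L\le L\sin\tfrac\theta2\,\|k\|_L .$$

We have $k^+=k-k^-$, and the azimuthal mean of $k^-$ is $\sin^2(\theta/2)\,k$. So the azimuthal mean of $\|k^+\|_L^2$ is at most $(1+L^2\sin^2\frac\theta2)\|k\|_L^2$. Since $t\mapsto t^{p/2}$ is concave and subadditive, the azimuthal mean of $\psi(k^+)$ is at most $(1+L^p\sin^p\frac\theta2)\psi(k)$. By (6),
$$c_*\le\frac{\Lambda(p)}p\le\frac K{2L}+\frac{2L^p}p\int b\,\sin^p\tfrac\theta2\,d\sigma. \tag{13}$$

Taking $L=K^{1/(p+1)}$ gives $c_*=O(K^{p/(p+1)})$ for every $p\in(2s,2)$. The exponent is smaller than $2/3$, so $c_*<\beta$ for large $K$, and hence $\gamma>0$.

In the cutoff case, take $L=K$ and $p=1/\log K$. For $K\ge2$ this gives
$$c_*\le\tfrac12+2e\Big(\int b\,d\sigma\Big)\log K.$$

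### The isotropic kernel

Let $b=1/4\pi$, so that $\bar b=1/2$.

First let $K\ge1000$. In (13), take $p=1/2$ and $L=K^{2/3}/2$. The integral equals $4/5$, so $c_*<3.3K^{1/3}$. By (12), $(2\beta+\frac12)^3>K^2/3$. Therefore
$$\beta>0.34K^{2/3}-0.25>3.3K^{1/3}>c_*,$$
and $\gamma>0$.

Now let $K\le1.2$. Since $K=\frac x2(1+\frac23x^2)$, we have $x^2\le3/2$. Divide $q$ by its trace $3+2x^2$, and call the resulting matrix $B$. Its eigenvalues are
$$\frac1{3+2x^2},\qquad\frac{1+x^2\pm x\sqrt{1+x^2}}{3+2x^2}.$$
They lie in $[0.09,0.75]$, and
$$\operatorname{tr}B^2=1-\frac{6(1+x^2)}{(3+2x^2)^2}\le\frac7{12}.$$

Use $\mathcal Lq=2\beta q$ and the second and fourth moments of the uniform measure on $\mathbb S^2$. For $|k|=1$ they give
$$\begin{aligned}8\big(\mathcal L(q^2)-4\beta q^2\big)&=8\int b\,\big[(q(k^+)-q)^2+(q(k^-)-q)^2-q^2\big]d\sigma\\&=q^2-2q+\tfrac43|Bk|^2+\frac{1+2\operatorname{tr}B^2}{15}.\end{aligned}$$

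The last expression is convex in the squared coordinates of $k$ in an eigenbasis of $B$. Its maximum is therefore attained at an eigenvector, with eigenvalue $\omega$ say. There it is at most $\frac73\omega^2-2\omega+\frac{13}{90}$, which is negative on $[0.09,0.75]$. By (6), $\Lambda(4)<4\beta$, so $\gamma<0$. ∎
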